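\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newtheorem{definition}{Definition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}{\bf\Large The critical three-dimensional $O(\infty)$ model\\[2mm]
with pinned spins}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the $O(N)$ model on $\Z^3$ in the limit $N\to\infty$, at its critical temperature, in an arbitrary field $H$ with values in $[0,\infty]$. The magnetization solves $-\Delta m+Vm=H$, where the absorption coefficient $V$ depends nonlocally on $m$. We prove that $m$ is comparable, with absolute constants, to a Wiener series of nonlinear capacities. When the spins are pinned outside a bounded Lipschitz domain, we prove that the magnetization and the two-point function have M\"obius covariant scaling limits. We deduce the exact law of critical adsorption in a half-space. We also show that a pinned compact set survives in the scaling limit if and only if its Bessel capacity $C_{5/3,3/2}$ is positive. As a consequence, the description of critical profiles by the Yamabe metric, proposed by Gori and Trombettoni, fails for this model.
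\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$ be the Laplacian of $\Z^3$, let $\Gamma$ be the Green function of $-\Delta$, and put $\beta=\Gamma(0)$. A \emph{field} is a function $H:\Z^3\to[0,\infty]$. We call it \emph{confining} if $\Lambda=\{H<\infty\}$ is finite. In that case the $O(N)$ model is the probability measure on unit vectors $S_x\in\R^N$, $x\in\Lambda$, with density proportional to
\begin{equation}\label{gibbs}
\exp\Big(N\beta\sum_{x\sim y}S_x\cdot S_y+N\beta\sum_{x\in\Lambda}H(x)\,S_x\cdot e\Big).
\end{equation}
Here $e$ is a unit vector, the spins outside $\Lambda$ are pinned to $e$, and the first sum runs over the edges which meet $\Lambda$. The number $\beta$ is the critical inverse temperature at $N=\infty$. Our subject is the behavior of
$$m_H(x)=\lim_{N\to\infty}\langle S_x\cdot e\rangle,\qquad Q_H(x,y)=\lim_{N\to\infty}\langle S_x\cdot S_y\rangle .$$
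These limits exist, and $m=m_H$ solves, together with a potential $V=V_H\ge0$, the problem
\begin{equation}\label{gap}
\begin{array}{rll}
-\Delta m+Vm&\!\!\!=H\quad&\mbox{in }\Lambda,\\[1mm]
\Gamma(0)-G_{\Lambda,V}(x,x)&\!\!\!=\beta m(x)^2\quad&\mbox{in }\Lambda,\\[1mm]
m&\!\!\!=1&\mbox{in }\Lambda^c,
\end{array}
\end{equation}
where $G_{\Lambda,V}$ is the Dirichlet Green kernel of $-\Delta+V$ in $\Lambda$. Moreover $Q_H=\beta^{-1}G_{\Lambda,V}+m\otimes m$. For a general field we replace $H$ by $\infty$ outside a large ball and let the radius tend to infinity. The limit is monotone.

For translation invariant systems $V$ is constant and one obtains the spherical model, as was found by Stanley \cite{St}; see Aru and Korzhenkova \cite{AK} for a recent rigorous treatment. Knops \cite{Kn} observed that otherwise the multiplier $V$ varies in space. The resulting equations have been solved in a few symmetric geometries, starting from a scale invariant ansatz in the continuum. This was done by Bray and Moore \cite{BM} for a half-space with a free surface (see also \cite{DR}), by Ohno and Okabe \cite{OO} for a half-space with an ordered surface (see also \cite{Me}), and by Cuomo, Komargodski and Mezei \cite{CKM} for a pinned line. Conformal invariance of the bulk fixed point is derived by renormalization group methods in \cite{CPRW}.

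Three predictions concern pinned boundaries. According to Fisher and de Gennes \cite{FG}, the magnetization decays like a power of the distance to the wall, here with exponent $1/2$. According to Cardy \cite{Ca} and Burkhardt and Eisenriegler \cite{BE}, it has a conformally covariant scaling limit in every regular domain. Gori and Trombettoni \cite{GT} proposed that this limit is determined by a complete conformal metric of constant curvature. When the anomalous dimension vanishes, as it does at $N=\infty$, their metric is the Yamabe metric of Loewner and Nirenberg \cite{LN}. To our knowledge, none of these statements had been proved or disproved for the lattice model (\ref{gap}).

When $V$ is a power of the unknown, much more is known. Baras and Pierre \cite{BP} characterized the admissible measures and the removable sets for $-\Delta u+u^q=\mu$ by the Bessel capacity $C_{2,q'}$. Labutin \cite{La} and Marcus and V\'eron \cite{MV} estimated maximal solutions by Wiener series. Among spin systems, Pemantle and Peres \cite{PP} showed that a nonlinear capacity governs the effect of a plus boundary condition for the Ising model on a tree.

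In this article we build such a theory for (\ref{gap}) and use it to decide the three predictions. We denote closed balls by $B(x,\ell)$, and $B_\ell=B(0,\ell)$.

\begin{definition}
The Wolff potential of $\mu:\Z^3\to[0,\infty)$ and the capacity of a field $H$ are
$$\W[\mu](x)=\sum_{j\ge0}2^{-j}\mu(B(x,2^j))^2,$$
$$\Ca(H)=\sup\{\mu(\Z^3):\ 0\le\mu\le H,\ \W[\mu]\le1\mbox{ in }\Z^3\}.$$
\end{definition}

Our first result holds without any assumption on the field.

\begin{teo}\label{T1}
There is an absolute constant $C$ such that, for every $H:\Z^3\to[0,\infty]$ and every $x\in\Z^3$,
\begin{equation}\label{main}
C^{-1}\sum_{j\ge0}2^{-j}\,\Ca\big(H1_{B(x,2^j)}\big)\le m_H(x)\le C\sum_{j\ge0}2^{-j}\,\Ca\big(H1_{B(x,2^j)}\big).
\end{equation}
\end{teo}

Next let $\Omega\ne\R^3$ be open and $\rho(x)={\rm dist}(x,\Omega^c)$. For $h>0$ we take $H(n)=0$ if $\rho(hn)>h$ and $H(n)=\infty$ otherwise, and we set
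\begin{equation}\label{resc}
u_h(x)=(\beta/h)^{1/2}\,m_H(x/h),\qquad Q_h(x,y)=(\beta/h)\,Q_H(x/h,y/h).
\end{equation}
Functions on $h\Z^3$ are extended as constants on the cubes centered at the lattice points. For $0\le V\in L^\infty_{loc}(\Omega)$, let $G_{\Omega,V}$ be the minimal Green function of $-\Delta+V$ in $\Omega$, and let
$$r_{\Omega,V}(x)=\lim_{y\to x}\Big(\frac1{4\pi|x-y|}-G_{\Omega,V}(x,y)\Big).$$

\begin{definition}
A profile in $\Omega$ is a positive continuous function $u$ such that
\begin{equation}\label{cont}
-\Delta u+Vu=0\quad\mbox{in }\mathcal D'(\Omega),\qquad r_{\Omega,V}=u^2\quad\mbox{in }\Omega,
\end{equation}
for some $V\ge0$ with $\rho^2V\in L^\infty(\Omega)$.
\end{definition}

\begin{teo}\label{T2}
Assume that $\Omega\subset\R^3$ is a bounded Lipschitz domain. Then there is a smallest profile $u_\Omega$ in $\Omega$. If $V$ is its potential and $Q_\Omega=G_{\Omega,V}+u_\Omega\otimes u_\Omega$, then, as $h\to0$,
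$$u_h\to u_\Omega,\qquad Q_h\to Q_\Omega,$$
locally uniformly in $\Omega$ and off the diagonal of $\Omega\times\Omega$ respectively. If a M\"obius transformation $f$, with conformal factor $|f'|$, maps $\Omega$ onto a bounded Lipschitz domain $\Omega'$, then
\begin{equation}\label{cov}
\begin{array}{l}
u_\Omega(x)=|f'(x)|^{1/2}\,u_{\Omega'}(f(x)),\\[1mm]
Q_\Omega(x,y)=|f'(x)|^{1/2}|f'(y)|^{1/2}\,Q_{\Omega'}(f(x),f(y)).
\end{array}
\end{equation}
\end{teo}

The limit $N\to\infty$ is always taken first, and we make no claim for finite $N$. Nor do we claim that (\ref{cont}) has no other profile than $u_\Omega$.

The main difficulty is that (\ref{gap}) gives no pointwise relation between $V$ and $m$, so the test function method of \cite{BP} is not available. We replace it by an inequality valid for every nonnegative potential (Proposition \ref{P1}(ii)). It shows that the field, weighted by the probability of escaping the absorption, always has a bounded Wolff potential.

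{\it We also prove that $m_H\sim(4\pi\beta n)^{-1/2}$ at distance $n$ from a pinned half-space, that a pinned compact set disappears in the scaling limit exactly when its capacity $C_{5/3,3/2}$ is zero, and that $u_\Omega$ is not in general a multiple of the Loewner--Nirenberg solution.}

Section 2 contains the estimates on Green kernels and a correlation inequality derived from Kato's inequality. Theorems \ref{T1} and \ref{T2} are proved in Sections 3 and 4. In Section 5 we treat balls and half-spaces, and then arbitrary closed sets.

\section{Linear estimates}

\subsection{The diagonal of the Green kernel}

In Sections 2 and 3, $c$ and $C$ are absolute positive constants, and $a\asymp b$ means $cb\le a\le Cb$. We write $\partial\Lambda$ for the outer vertex boundary of $\Lambda$. We use standard facts on discrete harmonic and subharmonic functions \cite{LL}, in particular $\Gamma(x)=(4\pi|x|)^{-1}+O(|x|^{-3})$. This implies
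\begin{equation}\label{3G}
\begin{array}{c}
\Gamma(x)\asymp(1+|x|)^{-1},\qquad \Gamma^2*\Gamma^2\asymp\Gamma,\\[1mm]
\Gamma(x-z)\Gamma(z-y)\le C\,\Gamma(x-y)\big(\Gamma(x-z)+\Gamma(z-y)\big),
\end{array}
\end{equation}
where $\Gamma^2$ is the pointwise square. For $V\ge0$ we set
$$r_{\Lambda,V}(x)=\Gamma(0)-G_{\Lambda,V}(x,x).$$
This quantity increases with $V$ and decreases with $\Lambda$. When $\Lambda=\Z^3$ we write $G_V$ and $r_V$. By the maximum principle, $G_V(\cdot,y)$ is the only solution of $(-\Delta+V)g=\delta_y$ which tends to $0$ at infinity.

\begin{lemma}\label{L1}
Let $V\ge0$ and $\ell>0$. If $B(x,\ell)\subset\Lambda$ and $V\le K\ell^{-2}$ in $B(x,\ell)$, then $r_{\Lambda,V}(x)\le C(1+K)/\ell$. If $x\in\Lambda\subset B(x,\ell)$ and $\ell\ge1$, then $r_{\Lambda,V}(x)\ge c/\ell$.
\end{lemma}
{\bf Proof.} Since $r_{\Lambda,V}\le\beta$, we may assume $\ell\ge1$. Put $B=B(x,\ell)$. The function $\Gamma(x-\cdot)-G_{B,0}(x,\cdot)$ is harmonic in $B$ with boundary values $\asymp1/\ell$. Hence $r_{B,0}(x)\asymp1/\ell$, which gives the second assertion. For the first, the resolvent identity yields
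$$r_{\Lambda,V}(x)\le r_{B,V}(x)\le r_{B,0}(x)+K\ell^{-2}\sum_{z\in B}\Gamma(x-z)^2\le C(1+K)/\ell.$$
\fin

The next proposition compares $r_V$ with the strength of the absorption, in both directions.

\begin{proposition}\label{P1}
There is an absolute constant $\epsilon_0>0$ such that the following holds for every $V:\Z^3\to[0,\infty)$.\smallskip

\noindent(i) If $\Gamma^2*r_V\le\epsilon_0$ in $\Z^3$, then $G_V(x,y)\ge\frac12\Gamma(x-y)$ for all $x,y$.\smallskip

\noindent(ii) If $\Delta\psi=V\psi$ and $0\le\psi\le1$ in $\Z^3$, then
\begin{equation}\label{key}
\psi^2r_V\le\tfrac12\,\Gamma^2*\Delta(\psi^2)\qquad\mbox{and}\qquad \Gamma^2*(\psi^2r_V)\le C.
\end{equation}
\end{proposition}
{\bf Proof.} {\bf (i)} Let $V_s=sV1_{B_R}$ with $0\le s\le1$. We have $G_{V_s}=\Gamma-\Gamma V_sG_{V_s}\ge\Gamma-\Gamma V_s\Gamma$. By (\ref{3G}) there is an absolute $\delta>0$ such that $\|\Gamma*V_s\|_\infty\le\delta$ implies $G_{V_s}\ge\Gamma/2$. In that case
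$$r_V(x)\ge r_{V_s}(x)=\sum_z\Gamma(x-z)V_s(z)G_{V_s}(z,x)\ge\tfrac12\,\Gamma^2*V_s(x).$$
Therefore $\Gamma*V_s\le C\,\Gamma^2*\Gamma^2*V_s\le2C\epsilon_0\le\delta/2$ if $\epsilon_0$ is small. Thus the linear function $s\mapsto\|\Gamma*V_s\|_\infty$ never takes the value $\delta$, and $G_{V_1}\ge\Gamma/2$. We conclude by letting $R\to\infty$.\smallskip

\noindent{\bf (ii)} The function $\psi^2$ is subharmonic with values in $[0,1]$. Hence $\Delta(\psi^2)\ge0$ and $\Gamma*\Delta(\psi^2)\le1$. Let $\mathcal E(f)=\sum f(-\Delta+V)f$. For $g$ with finite support, the equation of $\psi$ gives
\begin{align*}
\mathcal E(\psi g)&=\sum_{\{z,z'\}:\,z\sim z'}\psi(z)\psi(z')\,(g(z)-g(z'))^2\\
&\le\frac12\sum_z\psi(z)^2\sum_{z'\sim z}(g(z)-g(z'))^2
=\frac12\sum g^2\Delta(\psi^2)-\sum\psi^2g\,\Delta g.
\end{align*}
Fix $y$ with $\psi(y)>0$, and take $g=G_{B_R,0}(\cdot,y)$ and $f=\psi g/\psi(y)$. Then
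$$G_V(y,y)\ge2f(y)-\mathcal E(f)\ge g(y)-\frac{\Gamma^2*\Delta(\psi^2)(y)}{2\psi(y)^2}.$$
As $R\to\infty$, $g(y)\to\Gamma(0)$, which proves the first inequality in (\ref{key}). The second follows by convolution with $\Gamma^2$ and (\ref{3G}). \fin

\begin{lemma}\label{L2}
For every $\mu\ge0$ there holds $\Gamma^2*(\Gamma*\mu)^2\le C\,\W[\mu]$.
\end{lemma}
{\bf Proof.} It suffices to consider the origin. Put $\theta_k=2^{-k/2}\mu(B_{2^k})$. By Minkowski's inequality, the quadratic mean of $\Gamma*\mu$ on $B_{2^j}$ is at most $C\sum_{k\ge j}2^{-k}\mu(B_{2^k})$. Hence, by Young's inequality,
$$\Gamma^2*(\Gamma*\mu)^2(0)\le C\sum_{j\ge0}\Big(\sum_{k\ge j}2^{(j-k)/2}\theta_k\Big)^2\le C\sum_{k\ge0}\theta_k^2.$$
\fin

On $h\Z^3$ we use the Laplacian $\Delta_h$ normalized by $h^{-2}$, and Green kernels are taken with respect to $h^3$ times the counting measure. Thus $\Gamma_h(x)=h^{-1}\Gamma(x/h)$. Lemma \ref{L1} is unchanged by this scaling, and it also holds in $\R^3$ with the same proof.

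\begin{lemma}\label{L3}
Let $\Omega$ be a bounded Lipschitz domain. Assume that the sets $\Lambda_h\subset\Omega\cap h\Z^3$ eventually contain the lattice points of any compact subset of $\Omega$, and that $W_h\ge0$ is locally uniformly bounded and converges locally weakly-$*$ to $W$. Then
$$\Gamma_h(x-y)-G_{\Lambda_h,W_h}(x,y)\to\frac1{4\pi|x-y|}-G_{\Omega,W}(x,y)$$
locally uniformly in $\Omega\times\Omega$, diagonal included.
\end{lemma}
{\bf Proof.} Denote the kernel by $G_h$ and the left-hand side by $R_h$. Since $0\le G_h\le\Gamma_h$, both $R_h(x,\cdot)$ and $-\Delta_hR_h(x,\cdot)=W_hG_h(x,\cdot)$ are bounded in $L^2_{loc}(\Omega)$, uniformly in $x$ and $h$. In a ball compactly contained in $\Omega$, $R_h(x,\cdot)$ is therefore the sum of the $\Gamma_h$-potential of a function bounded in $L^2$ and of a harmonic function bounded in $L^2$. Both terms are locally bounded and H\"older continuous on the lattice, uniformly in $h$. As $R_h$ is symmetric, every sequence $h\to0$ has a subsequence along which $R_h$ converges locally uniformly to a continuous function $R$.

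The function $G=(4\pi|x-y|)^{-1}-R$ is a nonnegative fundamental solution of $-\Delta+W$, so $G\ge G_{\Omega,W}$. Also $G\le G_{\Omega,0}$, because the Green kernel of $-\Delta_h$ in $\Omega\cap h\Z^3$ converges weakly to $G_{\Omega,0}$. Hence $(G-G_{\Omega,W})(x,\cdot)$ is nonnegative, subharmonic, and tends to $0$ on $\partial\Omega$. It must vanish. \fin

\subsection{A Kato type inequality}

Let $I$ be a finite set. A \emph{coupling} is a symmetric matrix $J$ on $I$ with zero diagonal and nonnegative entries. Inequalities between matrices are entrywise, and $\circ$ is the entrywise product. If $D$ is diagonal and $D-J$ is positive definite, then $(D-J)^{-1}\ge0$.

The next lemma is a form of the theorem that entrywise squares of inverse $M$-matrices are inverse $M$-matrices, due to Chen \cite{Ch}; see also Dellacherie, Mart\'{\i}nez and San Mart\'{\i}n \cite{DMS}. We give a short proof by a vector-valued version of Kato's inequality \cite{Ka}.

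\begin{lemma}\label{L4}
Let $L=D-J$ be positive definite and $Q=L^{-1}$. If $s\ge0$ and $Ls\ge0$, then $(Q\circ Q)^{-1}s^2\ge0$.
\end{lemma}
{\bf Proof.} The matrix $Q\circ Q$ is positive definite. Let $w$ minimize $\frac12\langle w,(Q\circ Q)w\rangle-\langle w,s^2\rangle$ over $w\ge0$, and define $p\ge0$ by $p^2=(Q\circ Q)w$. Then $p\ge s$, and $w_x=0$ wherever $p_x>s_x$.

The matrix $M=Q\,{\rm diag}(w)\,Q$ is positive semidefinite with diagonal $p^2$, so $M_{xy}\le p_xp_y$. This gives Kato's inequality
$$p_x(Lp)_x\le(LM)_{xx}=w_xQ_{xx}.$$
Consequently $L(p-s)\le0$ on $\{p>s\}$, and $\langle p-s,L(p-s)\rangle\le0$. Thus $p=s$. \fin

On positive definite matrices with unit diagonal, the strictly concave function $\log\det Q+{\rm tr}(JQ)$ has a unique maximum point $Q(J)$. Among these matrices it is characterized by
\begin{equation}\label{char}
Q(J)^{-1}=D(J)-J\quad\mbox{with }D(J)\mbox{ diagonal}.
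\end{equation}
In particular
\begin{equation}\label{diag}
D(J)_x=1+\sum_yJ_{xy}Q(J)_{xy}.
\end{equation}
We need the analogue at $N=\infty$ of the second Griffiths inequality. See \cite{Gi} for $N\le2$, and \cite{Ab} for a discussion of finite $N\ge3$.

\begin{proposition}\label{P2}
If $J\le J'$ are couplings, then $Q(J)\le Q(J')$ and $D(J)\le D(J')$.
\end{proposition}
{\bf Proof.} The map $D\mapsto{\rm diag}(D-J)^{-1}$ has the invertible Jacobian $-Q\circ Q$, so $Q$ and $D$ are smooth in $J$. Differentiate with respect to $J_{ab}=J_{ba}$, and put $u_x=Q_{xa}$, $v_x=Q_{xb}$. Then
$$\dot Q_{xy}=u_xv_y+v_xu_y-(Q\dot DQ)_{xy}.$$
Since $\dot Q_{xx}=0$, we have $(Q\circ Q)\dot D=s^2$ with $s=\sqrt{2uv}$. From $Ju\le Du$, $Jv\le Dv$ and the Cauchy--Schwarz inequality we get $Js\le Ds$. Lemma \ref{L4} gives $\dot D\ge0$. Thus $Q\dot DQ$ is positive semidefinite with diagonal $s^2$, and
$$(Q\dot DQ)_{xy}\le s_xs_y=2\sqrt{u_xv_y\,v_xu_y}\le u_xv_y+v_xu_y.$$
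Hence $\dot Q\ge0$. \fin

\section{Proof of Theorem \ref{T1}}

We begin with existence and comparison for (\ref{gap}).

\begin{proposition}\label{P3}
Let $H$ be confining and $\Lambda=\{H<\infty\}$.\smallskip

\noindent(i) The limits $m_H$ and $Q_H$ exist. There is $V_H\ge0$ such that (\ref{gap}) holds, and
\begin{equation}\label{QG}
\beta Q_H(x,y)=G_{\Lambda,V_H}(x,y)+\beta m_H(x)m_H(y)\ge\Gamma(x-y).
\end{equation}
Moreover $V_H(x)\le1/\beta$ if $H(x)=0$.\smallskip

\noindent(ii) If $H\le H'$, then $m_H\le m_{H'}$, and $V_H\le V_{H'}$ on $\{H'<\infty\}$.\smallskip

\noindent(iii) Let $W\ge0$ and $w>0$ satisfy
$$-\Delta w+Ww\ge H\ \mbox{ and }\ r_{\Lambda,W}\le\beta w^2\ \mbox{ in }\Lambda,\qquad w\ge1\ \mbox{ on }\partial\Lambda.$$
Then $m_H\le w$ in $\Lambda$, and $V_H(x)\le W(x)$ at every $x\in\Lambda$ where $r_{\Lambda,W}(x)=\beta w(x)^2$.
\end{proposition}
{\bf Proof.} We shall use the identity
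\begin{equation}\label{block}
\begin{pmatrix}P+ww^T&w\\ w^T&1\end{pmatrix}^{-1}=
\begin{pmatrix}P^{-1}&-P^{-1}w\\ -w^TP^{-1}&1+w^TP^{-1}w\end{pmatrix}.
\end{equation}

\noindent{\it Step 1: The limit $N\to\infty$.} Let $I=\Lambda\cup\{o\}$ and $S_o=e$. Put $J_{xy}=\beta$ on the edges of $\Lambda$ and $J_{xo}=\beta(H(x)+n(x))$, where $n(x)$ is the number of neighbors of $x$ outside $\Lambda$. By rotation invariance we may take $S_o$ uniformly distributed. For $N>|I|$, the Gram matrix $Q$ of $|I|$ independent uniform unit vectors has density proportional to $(\det Q)^{(N-|I|-1)/2}$. The weight (\ref{gibbs}) equals $\exp(\frac N2{\rm tr}(JQ))$. By Laplace's method the Gram matrix converges in probability to $Q(J)$. Define $V_H$ by $D(J)_x=\beta(6+V_H(x))$. Then (\ref{char}) and (\ref{block}) give (\ref{gap}) and the equality in (\ref{QG}).\smallskip

\noindent{\it Step 2: Pinning by large fields.} Let $B$ be a ball containing $\Lambda\cup\partial\Lambda$. Define $J^t$ on $B\cup\{o\}$ by $J^t_{xy}=\beta$ on the edges of $B$ and $J^t_{xo}=\beta\min\{H(x),t\}$. We claim that, as $t\to\infty$,
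\begin{equation}\label{pin}
Q(J^t)_{xy}\uparrow Q_H(x,y),\quad Q(J^t)_{xo}\uparrow m_H(x),\quad D(J^t)_z\uparrow\beta(6+V_H(z))
\end{equation}
for $x,y\in B$ and $z\in\Lambda$. Finite limits $Q$ and $D_z$ exist by Proposition \ref{P2} and (\ref{diag}). If $x\in B\setminus\Lambda$, then
$$\beta t\le D(J^t)_xQ(J^t)_{xo}\le(1+6\beta+\beta t)\,Q(J^t)_{xo},$$
so $Q_{xo}=1$. Since $Q$ is positive semidefinite, its rows $x$ and $o$ coincide.

Let $m=(Q_{zo})_{z\in\Lambda}$, and let $L$ be the $\Lambda\times\Lambda$ block of $D-J$. Passing to the limit in the rows of $(D(J^t)-J^t)Q(J^t)={\rm Id}$ indexed by $\Lambda$, we get $Lm=J_{\cdot o}$ and $LP={\rm Id}$, where $P=Q|_{\Lambda\times\Lambda}-mm^T$. The matrix $P$ is positive semidefinite, hence positive definite. By (\ref{block}) and (\ref{char}), the restriction of $Q$ to $I$ is $Q(J)$. This proves (\ref{pin}), and (ii) follows from Proposition \ref{P2}.\smallskip

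\noindent{\it Step 3: The sign of $V_H$.} Normalize $G_{B,0}$ to have unit diagonal. The resulting matrix is at least $\beta^{-1}G_{B,0}$. It has the form $Q(J'')$, where $J''$ is carried by the edges of $B$ and
$$J''_{xy}=\big(G_{B,0}(x,x)\,G_{B,0}(y,y)\big)^{1/2}\le\beta.$$
Adding $o$ as an isolated vertex and using (\ref{pin}), we obtain $G_{B,0}\le\beta Q_H$. Letting $B$ increase gives (\ref{QG}). Now (\ref{diag}) reads
$$\beta(6+V_H(x))=1+\beta\sum_{y\sim x}Q_H(x,y)+\beta H(x)m_H(x).$$
The right-hand side is at least $1+\sum_{y\sim0}\Gamma(y)=6\beta$. It is at most $1+6\beta$ if $H(x)=0$. This completes (i).\smallskip

\noindent{\it Step 4: Barriers.} Apply (\ref{block}) with $P=\beta^{-1}G_{\Lambda,W}$ and the restriction of $w$ to $\Lambda$. The assumptions give
$$P^{-1}w\ge\beta(H+n),\qquad g_x:=P_{xx}+w(x)^2\ge1.$$
After normalization to unit diagonal, the block matrix built from $P$ and $w$ therefore becomes $Q(J')$ for some $J'\ge J$. We have $Q(J')_{xo}=w(x)g_x^{-1/2}$ and $D(J')_x=g_x\beta(6+W(x))$. Proposition \ref{P2} gives (iii). \fin

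For a general field $H$, let $H^R=H$ in $B_R$ and $H^R=\infty$ elsewhere. By (ii), $m_{H^R}$ decreases to a limit $m_H$, and $V_{H^R}$ decreases to a limit $V_H\ge0$ on $\{H<\infty\}$. Statement (ii) remains true for general fields. The following bound is of Keller--Osserman type.

\begin{lemma}\label{KO}
If $\ell\ge1$ and $H=0$ in $B(x,\ell)$, then $V_H(x)\le C\ell^{-2}$ and $m_H(x)\le C\ell^{-1/2}$.
\end{lemma}
{\bf Proof.} By Proposition \ref{P3}(i) we may assume that $a=\ell/2$ is large. Put
$$\delta(y)=a-|y|,\qquad\Lambda=\{\delta>2\},\qquad p(y)=\frac{a^2}{a^2-|y|^2},\qquad W=\frac{\Delta p}p.$$
The function $p$ is convex and $p\asymp a/\delta$, and we have $0\le W\le C\delta^{-2}$ in $\Lambda$. By Lemma \ref{L1}, $r:=r_{\Lambda,W}$ satisfies $r\le C/\delta$ and $r(0)\ge c/a$.

Let $K^2$ be the maximum of $r/(\beta p^2)$ in $\Lambda$, attained at $y_0$. Then $c/a\le K^2\le C\delta(y_0)/a^2$, so $\delta(y_0)\ge ca$. On $\partial\Lambda$ we have $Kp\ge ca^{1/2}\ge1$. Proposition \ref{P3}(iii), with $w=Kp$ and the field $H_0$ equal to $0$ in $\Lambda$ and $\infty$ outside, gives
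$$V_{H_0}(y_0)\le W(y_0)\le Ca^{-2},\qquad\beta m_{H_0}(y_0)^2\le r(y_0)\le C/a.$$
Finally $\Lambda+x-y_0\subset B(x,\ell)$, so $H$ is bounded above by the translate of $H_0$ by $x-y_0$. The result follows by monotonicity. \fin

We call a field \emph{local} if it has finite values and finite support.

\begin{lemma}\label{L5}
(i) If $H$ is local and $V=V_H$, then
\begin{equation}\label{loc}
m_H=G_VH,\quad r_V=\beta m_H^2,\quad \Gamma(x-y)-G_V(x,y)\le\beta m_H(x)m_H(y).
\end{equation}
(ii) For arbitrary fields, $m_H=\sup\{m_{H'}:H'\le H,\ H'\mbox{ local}\}$ and $m_{H_1+H_2}\le m_{H_1}+m_{H_2}$.
\end{lemma}
{\bf Proof.} {\bf (i)} Any limit point of $G_{B_R,V_{H^R}}$ is a fundamental solution of $-\Delta+V$ between $0$ and $\Gamma$, hence equals $G_V$. So the last two relations follow from (\ref{gap}) and (\ref{QG}). The function $m_H$ solves $(-\Delta+V)m_H=H$ and tends to $0$ at infinity by Lemma \ref{KO}. This gives the first relation.\smallskip

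\noindent{\bf (ii)} If $H_1,H_2$ are local, then $V=V_{H_1+H_2}\ge V_{H_i}$, and so
$$m_{H_1+H_2}=G_VH_1+G_VH_2\le m_{H_1}+m_{H_2}.$$
If $H$ is confining, the local field $H'=\min\{H,t\}1_B$ satisfies $m_{H'}(x)\ge Q(J^t)_{xo}$, by Proposition \ref{P2} and by (\ref{pin}) applied to $(H')^R$. The supremum formula then follows from (\ref{pin}).

For general $H$, split a local field $H'\le H^R$ into its parts inside and outside $B_R$. By Lemma \ref{KO}, $m_{H'}(x)\le m_{H'1_{B_R}}(x)+CR^{-1/2}$ for large $R$. Since $m_H\le m_{H^R}$, the supremum formula holds for $H$. It extends the subadditivity to all fields. \fin

For a local field $H$, let $\psi_H$ be the largest solution of $\Delta\psi=V_H\psi$ in $\Z^3$ with values in $[0,1]$. It is the decreasing limit of the solutions equal to $1$ outside large balls. We put
$$M(H)=\sum_z\psi_H(z)H(z).$$

\begin{lemma}\label{L6}
There is an absolute constant $L\ge3$ such that, if $\ell\ge1$ and the local field $H$ is supported in $B_\ell$, then
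$$\psi_H(z)\ge\tfrac12\ \mbox{ for }|z|\ge L\ell,\qquad m_H(y)\asymp\frac{M(H)}{|y|}\ \mbox{ for }|y|\ge2L\ell.$$
\end{lemma}
{\bf Proof.} Outside $B_{2\ell}$ the function $m_H$ is subharmonic, is bounded by $C\ell^{-1/2}$, and tends to $0$. Comparison with a multiple of $\Gamma$ gives $m_H(y)\le C\ell^{1/2}/|y|$ there. By (\ref{loc}), if $L$ is large and $V=V_H$,
\begin{equation}\label{far}
\tfrac12\Gamma(z-y)\le G_V(z,y)\le\Gamma(z-y)\qquad\mbox{for }|y|,|z|\ge L\ell.
\end{equation}
Any limit point of $G_V(\cdot,y)/\Gamma(y)$ as $y\to\infty$ solves $\Delta\psi=V\psi$, takes values in $[0,1]$, and is at least $1/2$ for $|z|\ge L\ell$. This proves the first claim.

If $|y|\ge2L\ell$, then $G_V(\cdot,y)\asymp\psi_H/|y|$ on $\partial B_{L\ell}$ by (\ref{far}). By the maximum principle the same holds in $B_{L\ell}$. Multiplying by $H$ and summing gives the second claim. \fin

\noindent{\bf Proof of Theorem \ref{T1}.} We take $x=0$, and put $A_0=B_1$ and $A_j=B_{2^j}\setminus B_{2^{j-1}}$ for $j\ge1$. Since $\Ca(H1_{B_{2^j}})\le\sum_{i\le j}\Ca(H1_{A_i})$, the series in (\ref{main}) is comparable to
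$$\Sigma=\sum_{j\ge0}2^{-j/2}\theta_j,\qquad\mbox{where }\ \theta_j=2^{-j/2}\,\Ca(H1_{A_j})\le1.$$

\noindent{\it Step 1: The lower bound.} Let $\mu_j$ realize $\Ca(H1_{A_j})$. Let $k$ satisfy $\sum_{j\le k}\theta_j^2\le2$, and put $\mu=\sum_{j\le k}\mu_j\le H$. We claim that $\W[\mu]\le C$.

Let $y\in A_n$. A ball $B(y,2^i)$ with $i\le n-2$ meets only $A_{n-1}$, $A_n$ and $A_{n+1}$, so these radii contribute at most $9$ to $\W[\mu](y)$. If $i\ge n-1$, then $B(y,2^i)\subset B_{2^{i+2}}$, and
$$2^{-i/2}\mu(B(y,2^i))\le\sum_{j\le\min\{k,i+2\}}2^{(j-i)/2}\theta_j.$$
The claim follows from Young's inequality.

Let $0<\epsilon\le1$ and $V=V_{\epsilon\mu}$. By (\ref{loc}), $r_V=\beta m_{\epsilon\mu}^2\le\beta\epsilon^2(\Gamma*\mu)^2$. Lemma \ref{L2} gives $\Gamma^2*r_V\le C\epsilon^2$. For an absolute choice of $\epsilon$, Proposition \ref{P1}(i) applies, and
$$m_H(0)\ge m_{\epsilon\mu}(0)\ge\frac\epsilon2\,\Gamma*\mu(0)\ge c\sum_{j\le k}2^{-j/2}\theta_j.$$
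If $\sum_j\theta_j^2\le2$, we let $k\to\infty$. Otherwise we take the first $k$ with $\sum_{j\le k}\theta_j^2\ge1$. Then
$$\sum_{j\le k}2^{-j/2}\theta_j\ge2^{-k/2}\ge c\sum_{j>k}2^{-j/2}\theta_j.$$
In both cases $m_H(0)\ge c\Sigma$.\smallskip

\noindent{\it Step 2: $M(H)\le C\,\Ca(H)$ for local $H$.} Put $\nu=\psi_HH$. Then $\nu\le H$ and $\nu(\Z^3)=M(H)$, so it suffices to prove that $\W[\nu]\le C$.

Fix $z\in\Z^3$ and $\ell=2^j$. Let $H'=H1_{B(z,\ell)}$, and let $s$ be the maximum of $\psi_H$ on $\partial B(z,4L\ell)$, attained at $y_0$. Since $\psi_H$ is subharmonic, $\psi_H\le s$ in $B(z,4L\ell)$. Since $V_H\ge V_{H'}$, it is also a subsolution for $-\Delta+V_{H'}$. Lemma \ref{L6} and the maximum principle give $\psi_H\le2s\psi_{H'}$ in $B(z,L\ell)$. Hence
$$\nu(B(z,\ell))\le2s\,M(H').$$
The mean value inequality for $\psi_H^2$ gives $s^2\le C\ell^{-3}\sum_{B(y_0,\ell)}\psi_H^2$. In $B(y_0,\ell)$ we have $m_H\ge m_{H'}\ge cM(H')/\ell$, again by Lemma \ref{L6}. Therefore
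\begin{align*}
\ell^{-1}\nu(B(z,\ell))^2&\le C\ell^{-2}\sum_{B(y_0,\ell)}\psi_H^2m_H^2\\
&\le C\sum_{2L\ell\le|y-z|\le6L\ell}\Gamma(z-y)^2\,\psi_H(y)^2\,r_{V_H}(y).
\end{align*}
These shells have bounded overlap as $j$ varies. Summing over $j$ and using (\ref{key}), we obtain
$$\W[\nu](z)\le C\,\Gamma^2*(\psi_H^2r_{V_H})(z)\le C.$$

\noindent{\it Step 3: The upper bound.} By Lemma \ref{L5}(ii) we may assume that $H$ is local. If $\ell=2^j/(4L)\ge1$, we divide $A_j$ into at most $C$ sets $E$, each contained in a ball of radius $\ell$ centered in $A_j$. The center is at distance at least $2L\ell$ from the origin. By Lemma \ref{L6} and Step 2,
\begin{equation}\label{piece}
m_{H1_E}(0)\le C2^{-j}\,\Ca(H1_{A_j}).
\end{equation}
If $2^j<4L$, we divide $A_j$ into single points $E=\{z\}$. Then
$$m_{H1_E}(0)\le\min\{1,\beta H(z)\},\qquad \Ca(H1_E)\ge\min\{2^{-1/2},H(z)\},$$
so (\ref{piece}) holds again. By subadditivity, $m_H(0)\le C\Sigma$. \fin

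\begin{remark}\rm
For a constant field $H\le1$ we have $\Ca(H1_{B_\ell})\asymp\min\{H\ell^3,\ell^{1/2}\}$, and (\ref{main}) gives back the critical isotherm $m\asymp H^{1/5}$ of the spherical model. A pinned segment of length $\ell$ has capacity $\asymp\ell^{1/2}$, as the uniform measure shows. Hence $m\asymp n^{-1/2}$ at distance $n\ge1$ from a pinned coordinate axis.
\end{remark}

\section{Proof of Theorem \ref{T2}}

In this section the constants may depend on $\Omega$ and on the profile under consideration.

\begin{lemma}\label{L7}
Let $\Omega$ be a bounded Lipschitz domain and $u$ a profile with potential $V$. Then $u\asymp\rho^{-1/2}$ and $|\nabla u|\le C\rho^{-3/2}$. Moreover, for every $a>0$,
\begin{equation}\label{pert}
r_{\Omega,V+a\rho^{-2}}\le(1+Ca)\,u^2\quad\mbox{in }\Omega.
\end{equation}
\end{lemma}
{\bf Proof.} Lemma \ref{L1} gives $u^2\le C/\rho$. The number $r_{\Omega,0}(x)$ is the integral of $(4\pi|x-\cdot|)^{-1}$ against the harmonic measure at $x$. In a Lipschitz domain this measure gives mass at least $c$ to $B(x,2\rho(x))$. Hence $u^2\ge r_{\Omega,0}\ge c/\rho$. The gradient bound follows from interior estimates.

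By the resolvent identity on an exhaustion of $\Omega$,
$$r_{\Omega,V+a\rho^{-2}}(x)-r_{\Omega,V}(x)\le a\int_\Omega g^2\rho^{-2}dy,\qquad g=G_{\Omega,0}(x,\cdot).$$
Let $k=1/\rho(x)$. The set $\{g>k\}$ lies in $B(x,\rho(x)/2)$ and contributes at most $Ck$ to the integral. On the remaining set we use Hardy's inequality for Lipschitz domains \cite{Ne}:
$$\int_\Omega\min\{g,k\}^2\rho^{-2}dy\le C\int_\Omega|\nabla\min\{g,k\}|^2dy=Ck.$$
Since $k\le Cu(x)^2$, (\ref{pert}) follows. \fin

\noindent{\bf Proof of Theorem \ref{T2}.} {\it Step 1: Subsequential limits are profiles.} Let $\Omega_h=\{x\in h\Z^3:\rho(x)>h\}$ and $V_h(x)=h^{-2}V_H(x/h)$. By (\ref{gap}) and (\ref{QG}), in $\Omega_h$,
\begin{equation}\label{gaph}
\Delta_hu_h=V_hu_h,\qquad r_{\Omega_h,V_h}=u_h^2,\qquad Q_h=G_{\Omega_h,V_h}+u_h\otimes u_h.
\end{equation}
By Lemma \ref{KO}, $0\le V_h\le C\rho^{-2}$ where $\rho>4h$. Every sequence $h\to0$ therefore has a subsequence along which $V_h$ converges locally weakly-$*$ to some $V$ with $0\le V\le C\rho^{-2}$. By Lemma \ref{L3}, $u_h\to r_{\Omega,V}^{1/2}>0$ locally uniformly along this subsequence. Passing to the limit in (\ref{gaph}), we see that the limit is a profile.\smallskip

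\noindent{\it Step 2: Every profile is an upper bound.} Let $u$ be any profile, with potential $V$. We prove that
\begin{equation}\label{sup}
\limsup_{h\to0}u_h\le u\quad\mbox{in }\Omega.
\end{equation}
We do this by turning $u$ into a lattice barrier which blows up slightly faster at the boundary.

Let $d\le1$ be a smooth regularized distance \cite[Ch.~VI]{Ste}, so that $d\asymp\rho$, $|\nabla d|\le C$ and $|D^2d|\le C/\rho$. By Lemma \ref{L7}, for $0<\kappa<1$,
$$\Delta(d^{-\kappa}u)\le V^\kappa d^{-\kappa}u,\qquad\mbox{where }\ V^\kappa=V+C_1\kappa\rho^{-2}.$$
Fix $t\in(1,2)$. By (\ref{pert}), for every small $\kappa$,
\begin{equation}\label{strict}
r_{\Omega,V^\kappa}<t^2u^2\quad\mbox{in }\Omega.
\end{equation}
Fix such a $\kappa$. Let $\chi_0$ be smooth, with values in $[0,1]$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For $\epsilon>0$ put $\chi=\chi_0(d/\epsilon)$ and
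$$v=t\,d^{-\kappa}\big(\chi u+(1-\chi)d^{-1/2}\big).$$
By Lemma \ref{L7}, $v\asymp\rho^{-1/2-\kappa}$ and $|\Delta v|\le C\rho^{-2}v$, with constants independent of $\epsilon$.

Define $v_h$ by the same formula, with $u$ replaced on the support of $\chi$ by its mollification at scale $h^{1/4}$. Put
$$\Lambda_h=\{x\in h\Z^3:\rho(x)>2h\},\qquad W_h=(\Delta_hv_h)_+/v_h\ \mbox{ in }\Lambda_h.$$
On compact subsets of $\Omega$, $v_h\to v$ in $C^1$ and $\Delta_hv_h-\Delta v_h\to0$ uniformly. Near $\partial\Omega$ we have $v_h=td^{-1/2-\kappa}$, and Taylor's formula applies. Hence there are $c_2,C_2>0$, independent of $\epsilon$, such that for $h<h(\epsilon)$,
\begin{equation}\label{crude}
v_h\ge c_2\rho^{-1/2-\kappa}\ \mbox{ in }\Omega,\qquad0\le W_h\le C_2\rho^{-2}\ \mbox{ in }\Lambda_h.
\end{equation}
Moreover $W_h\to W:=(\Delta v)_+/v$ almost everywhere.

By Lemma \ref{L1}, $r_{\Lambda_h,W_h}\le C_3/\rho$ in $\Lambda_h$, with $C_3$ independent of $\epsilon$. (Where $\rho\le4h$ this follows from $r_{\Lambda_h,W_h}\le\beta/h$.) So for every small $\sigma>0$, chosen independently of $\epsilon$, the inequality
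\begin{equation}\label{super}
r_{\Lambda_h,W_h}\le v_h^2
\end{equation}
holds at the points of $\Lambda_h$ outside $K=\{\rho\ge\sigma\}$.

We now choose $\epsilon$. Along a smooth exhaustion $D\uparrow\Omega$, the continuous functions $r_{D,V^\kappa}$ decrease to $r_{\Omega,V^\kappa}$. By (\ref{strict}) and compactness, there is $D$ with $K\subset D\Subset\Omega$ and $r_{D,V^\kappa}<t^2u^2$ on $K$. Take $\epsilon$ so small that $\chi=1$ in $D$. Then $W\le V^\kappa$ in $D$, and
$$r_{\Omega,W}\le r_{D,V^\kappa}<t^2u^2\le v^2\quad\mbox{on }K.$$
By Lemma \ref{L3}, (\ref{super}) also holds on $K$ for small $h$.

Finally, $\rho\le2h$ on $\partial\Lambda_h$, so (\ref{crude}) gives $v_h\ge(\beta/h)^{1/2}$ there for small $h$. Also $-\Delta_hv_h+W_hv_h\ge0$ in $\Lambda_h$ by construction. After rescaling, these are the assumptions of Proposition \ref{P3}(iii) for the model pinned outside $\Lambda_h$. Since $\Lambda_h\subset\Omega_h$, we get $u_h\le v_h$ in $\Lambda_h$. Thus $\limsup u_h\le td^{-\kappa}u$ on $K$. Letting $\sigma\to0$, then $\kappa\to0$ and $t\to1$, we obtain (\ref{sup}).\smallskip

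\noindent{\it Step 3: Convergence.} By Steps 1 and 2, every subsequential limit of $u_h$ is a profile lying below all profiles. So a smallest profile $u_\Omega$ exists, and $u_h\to u_\Omega$ locally uniformly. The only weak limit point of $V_h$ is $\Delta u_\Omega/u_\Omega$. The convergence of $Q_h$ then follows from (\ref{gaph}) and Lemma \ref{L3}.\smallskip

\noindent{\it Step 4: Covariance.} Put $j=|f'|$. Both domains are bounded, so $j$ is bounded above and below in $\Omega$, and $f$ is bi-Lipschitz on $\bar\Omega$. Let $u'$ be a profile in $\Omega'$ with potential $V'$, and set $u=j^{1/2}\,u'\circ f$ and $V=j^2\,V'\circ f$. By the Kelvin transformation, $\Delta u=Vu$ and
$$G_{\Omega,V}(x,y)=j(x)^{1/2}j(y)^{1/2}\,G_{\Omega',V'}(f(x),f(y)).$$
Since $|f(x)-f(y)|=j(x)^{1/2}j(y)^{1/2}|x-y|$, we have $r_{\Omega,V}=j\,r_{\Omega',V'}\circ f=u^2$. Thus $u'\mapsto u$ is an order preserving bijection between the profiles of the two domains. It maps $u_{\Omega'}$ to $u_\Omega$, and (\ref{cov}) follows. \fin

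\section{Applications}

\subsection{The case of a ball or a half-space}

Here we derive from the lattice model the formulas which were obtained in \cite{OO,Me} from the continuum ansatz.

\begin{teo}\label{T3}
(i) Let $\Omega$ be an open ball with center $a$ and radius $R$. Put $\lambda(x)=2R/(R^2-|x-a|^2)$, and let $\delta(x,y)$ be the distance for the hyperbolic metric $\lambda^2|dx|^2$. Then
$$u_\Omega=\Big(\frac\lambda{4\pi}\Big)^{1/2},\qquad Q_\Omega(x,y)=\frac{\lambda(x)^{1/2}\lambda(y)^{1/2}}{4\pi}\coth\delta(x,y).$$
(ii) If $H=\infty$ on $\{x_3\le0\}$ and $H=0$ elsewhere, then
$$\lim_{n\to\infty}n^{1/2}\,m_H(0,0,n)=(4\pi\beta)^{-1/2}.$$
\end{teo}
{\bf Proof.} {\bf (i)} The M\"obius group of the ball is transitive, so (\ref{cov}) shows that $u_\Omega$ is a multiple of $\lambda^{1/2}$. Its potential is therefore $V=\frac34\lambda^2$. With this potential, $-\Delta+V$ is conjugate to the Laplace--Beltrami operator of hyperbolic space, and
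$$G_{\Omega,V}(x,y)=\lambda(x)^{1/2}\lambda(y)^{1/2}\,\frac{\coth\delta(x,y)-1}{4\pi}.$$
Since $2\sinh(\delta/2)=\lambda(x)^{1/2}\lambda(y)^{1/2}|x-y|$, we find $u_\Omega^2=r_{\Omega,V}=\lambda/4\pi$. The formula for $Q_\Omega$ follows.\smallskip

\noindent{\bf (ii)} Let $\Omega=\{x_3>0\}$ and let $u_h$ be given by (\ref{resc}). It suffices to prove that $u_h(x)\to(4\pi x_3)^{-1/2}$. Comparison with large balls in $\Omega$ tangent to $\partial\Omega$ gives the upper bound.

For the lower bound let $D_R=\Omega\cap\{|x|<R\}$. By Lemmas \ref{L5}(ii) and \ref{KO},
$$u_{D_R}(x)\le\liminf_{h\to0}u_h(x)+CR^{-1/2}$$
for large $R$. Let $f$ be a M\"obius map of $\Omega$ onto the open unit ball $B$. Then $f(D_R)$ is a Lipschitz subdomain of $B$, and $u_{f(D_R)}\ge u_B$ by Proposition \ref{P3}(ii). By (\ref{cov}) and (i),
$$u_{D_R}\ge|f'|^{1/2}\,u_B\circ f=(4\pi x_3)^{-1/2}.$$
We conclude by letting $R\to\infty$. \fin

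\subsection{The case of an arbitrary closed set}

For a compact set $K\subset\R^3$, let ${\bf C}(K)$ be the supremum of $\mu(K)$ over the positive measures $\mu$ on $K$ such that
\begin{equation}\label{wolff}
\int_0^\infty\Big(\frac{\mu(B(x,s))}{s^{1/2}}\Big)^2\frac{ds}s\le1\qquad\mbox{for all }x\in\R^3.
\end{equation}
Note that ${\bf C}(B_s)\le s^{1/2}$. By the theorem of Hedberg and Wolff \cite{HW}, \cite[Ch.~4]{AH}, when $\alpha p<3$ the Bessel capacity $C_{\alpha,p}(K)$ is positive if and only if $K$ carries a nonzero positive measure for which
$$\int_0^1\big(s^{\alpha p-3}\mu(B(x,s))\big)^{1/(p-1)}\,\frac{ds}s$$
is bounded in $x$. Such a measure belongs to the dual of the Bessel potential space $L^{\alpha,p}(\R^3)$. In particular ${\bf C}$ and $C_{5/3,3/2}$ have the same compact null sets.

\begin{teo}\label{T4}
Let $F\subset\R^3$ be closed and nonempty, and let $u_h$ be given by (\ref{resc}) for $\Omega=\R^3\setminus F$. For $x\in\Omega$ put
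$$\mathcal S_F(x)=\int_0^\infty{\bf C}(F\cap B(x,s))\,\frac{ds}{s^2}.$$
Then, with absolute constants,
$$c\,\mathcal S_F(x)\le\liminf_{h\to0}u_h(x)\le\limsup_{h\to0}u_h(x)\le C\,\mathcal S_F(x).$$
In particular, if $F$ is compact, then $u_h\to0$ in $\Omega$ if and only if $C_{5/3,3/2}(F)=0$.
\end{teo}
{\bf Proof.} Let $H$ be the field in (\ref{resc}), let $hn$ be the lattice point nearest to $x$, and put $c_h(s)=h^{1/2}\,\Ca(H1_{B(n,s/h)})$. By Theorem \ref{T1},
$$u_h(x)\asymp\int_h^\infty c_h(s)\,\frac{ds}{s^2}.$$
We have $c_h(s)\le(2s)^{1/2}$ for $s\ge h$, and $c_h(s)=0$ for $s<\rho(x)/2$ when $h$ is small. By Fatou's lemma it suffices to show that
\begin{equation}\label{caps}
c\,{\bf C}(F\cap B(x,s/2))\le\liminf_{h\to0}c_h(s)\le\limsup_{h\to0}c_h(s)\le C\,{\bf C}(F\cap B(x,s)).
\end{equation}

Let $\mu$ be carried by $F\cap B(x,s/2)$ and satisfy (\ref{wolff}). Give each $k\in\Z^3$ the mass $h^{-1/2}\mu(q_k)$, where $q_k$ is the half-open cube of side $h$ centered at $hk$. For small $h$ this lattice measure is carried by pinned sites of $B(n,s/h)$, and its Wolff potential is at most $C$. This proves the first inequality in (\ref{caps}).

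Conversely, let $\mu^h$ realize $\Ca(H1_{B(n,s/h)})$. The measures $h^{1/2}\sum_k\mu^h(k)\delta_{hk}$ have mass $c_h(s)$. Their weak limits are carried by $F\cap B(x,s)$. By Fatou's lemma, the integral in (\ref{wolff}) is at most $C$ for these limits. This proves the last inequality. \fin

If $\Omega$ is a smooth bounded domain, we denote by $Y_\Omega$ the positive solution of $\Delta Y=Y^5$ in $\Omega$ which tends to infinity on $\partial\Omega$ \cite{LN}. The metric $Y_\Omega^4|dx|^2$ is complete and has constant scalar curvature. For the present model, the proposal of \cite{GT} states that $u_\Omega/Y_\Omega$ is constant. By Theorem \ref{T3} this is true for balls. In general it is false, even up to bounded factors.

\begin{corollary}
There exist smooth bounded domains $\Omega_k$ and a common point $x_0$ such that $u_{\Omega_k}(x_0)/Y_{\Omega_k}(x_0)\to0$. For large $k$, the function $u_{\Omega_k}/Y_{\Omega_k}$ is not constant.
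\end{corollary}
{\bf Proof.} Let $K$ be the symmetric Cantor set on a line whose $i$-th generation consists of $2^i$ intervals of length $\ell_i=(i+2)4^{-i}$. For any probability measure $\mu$ on $K$, summing over the intervals $E$ of generation $i$ gives
$$\int\mu(B(x,\ell_i))^2d\mu(x)\ge\sum_E\mu(E)^3\ge4^{-i}.$$
Since $\sum4^{-i}/\ell_i=\infty$, the integral in (\ref{wolff}) is unbounded. Hence ${\bf C}(K)=0$.

On the other hand $\sum(2^{-i}\ell_i^{-1/2})^4<\infty$. So the natural measure $\mu_0$ on $K$ satisfies the Hedberg--Wolff condition with $(\alpha,p)=(2,5/4)$, and $\mu_0\in W^{-2,5}(\R^3)$. By \cite{BP}, for such a measure the equation $-\Delta w+w^5=\mu_0$ has a nonnegative solution with zero boundary values in an open ball containing $K$. Extended by zero, $w$ is a continuous subsolution in $\R^3\setminus K$. As $\mu_0\ne0$ and $K$ has zero Lebesgue measure, $w(x_0)>0$ for some $x_0\notin K$.

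Let $\Omega_k\ni x_0$ be an increasing exhaustion of $\R^3\setminus K$ by smooth relatively compact domains. By the comparison principle, $Y_{\Omega_k}(x_0)\ge w(x_0)$. The set function ${\bf C}$ is continuous along decreasing sequences of compact sets, because (\ref{wolff}) is preserved under weak limits. By Theorems \ref{T2} and \ref{T4} and dominated convergence,
$$u_{\Omega_k}(x_0)\le C\,\mathcal S_{\Omega_k^c}(x_0)\to C\,\mathcal S_K(x_0)=0.$$

Finally, in any smooth bounded domain, $u_\Omega^2\ge r_{\Omega,0}\sim(8\pi\rho)^{-1}$ at the boundary, while comparison with balls gives $Y_\Omega\le C\rho^{-1/2}$ with an absolute constant. So the lower limit of $u_{\Omega_k}/Y_{\Omega_k}$ at $\partial\Omega_k$ is at least an absolute positive constant. This proves the second assertion. \fin

\end{document}
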